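\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\oo}{\mathcal O}
\newcommand{\TT}{\mathcal T}

\begin{document}

\title[Euler classes of rearranged ideal circles]{Euler classes of rearranged ideal circles, left-orderable Dehn surgeries and Anosov flows on circle bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be a pseudo-Anosov flow without perfect fits on a closed oriented $3$-manifold $N$, whose singular orbits $\gamma_i$ have $P_i$ prongs. We prove that $e(\Phi)+\sum m_i[\gamma_i]$ is the Euler class of a faithful action of $\pi_1(N)$ on the circle whenever $0\le m_i\le P_i-2$ and $2m_i\ne P_i-2$. It follows that for every hyperbolic fibered knot in $S^3$, all surgeries of slope $|r|<1/2$ have left-orderable fundamental group. For a hyperbolic knot with a lens space surgery, the same holds for all surgeries that are not L-spaces, with at most one exception. We also obtain Anosov flows on circle bundles over fibered hyperbolic $3$-manifolds with every Euler number allowed by the Milnor--Wood inequality.
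\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The fundamental group of a closed oriented surface of genus $g>1$ acts on its circle at infinity with Euler number $2-2g$. By a theorem of Ghys \cite{Gh}, every Anosov flow on a circle bundle over the surface comes from a finite cover of this one action. So the Euler number of the bundle divides $2g-2$, and Barbot and Fenley \cite{Ba-Fe} showed that each such bundle carries one or two Anosov flows.

One dimension higher, the natural replacement for the circle at infinity is the ideal circle of a pseudo-Anosov flow $\Phi$ on a closed oriented $3$-manifold $N$. The group $\pi_1(N)$ acts on it, with an Euler class $e(\Phi)\in H^2(N;\ZZ)$. Fenley, Mann and Potrie \cite{FMP} recently found that the associated circle bundle carries an Anosov flow when $N$ is hyperbolic and $\Phi$ is quasigeodesic. Which other Euler classes can one get from $\Phi$? The most important class is zero, since an action with Euler class zero lifts to the line and makes $\pi_1(N)$ left-orderable. We show that, in contrast with surfaces, one gets a whole box of classes. Write $[\gamma]\in H^2(N;\ZZ)$ for the Poincar\'e dual of a periodic orbit $\gamma$.

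\bigskip
\noindent{\bf Main Theorem.}
{\em Let $\Phi$ be a pseudo-Anosov flow without perfect fits on a closed oriented $3$-manifold $N$, with singular orbits $\gamma_1,\dots,\gamma_s$ having $P_1,\dots,P_s\ge3$ prongs. Let $m_1,\dots,m_s$ be integers with
$$0\le m_i\le P_i-2,\qquad 2m_i\ne P_i-2 .$$
Then $\pi_1(N)$ acts faithfully on the circle with Euler class $e(\Phi)+\sum_i m_i[\gamma_i]$.}
\bigskip

The equality holds in integral cohomology, so it applies to rational homology spheres. The L-space conjecture \cite{BGW} predicts that an irreducible rational homology sphere has left-orderable fundamental group exactly when it is not an L-space. In particular, every nontrivial knot in $S^3$ should have an interval of left-orderable surgeries around the slope $0$. Our main application is the following (Theorem \ref{th:knots} gives a more precise criterion).

\begin{theorem}\label{th:A}
Let $K\subset S^3$ be a hyperbolic fibered knot. Then $\pi_1(S^3_r(K))$ is left-orderable:
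\begin{enumerate}
\item for every rational $r$ with $|r|<1/2$;
\item for all but finitely many rational $r<1$, if the fractional Dehn twist coefficient of $K$ is positive;
\item for every rational $r$ such that $S^3_r(K)$ is not an L-space, with at most one exception, if $K$ has a lens space surgery.
\end{enumerate}
\end{theorem}

Every knot with a lens space surgery is fibered \cite{Ni}. Taut foliations for the slopes in (1) and (2) were constructed by Roberts \cite{Ro}. As far as we know, intervals of left-orderable slopes had been obtained only for particular families of knots or under extra hypotheses. These are conditions on the roots of the Alexander polynomial in the work of Culler--Dunfield, Herald--Zhang and Gao \cite{Cu-Du,He-Zh,Gao}, and orientability of the invariant foliations of the monodromy in the work of Zung and Zhao \cite{Zu,Zh}. Without such hypotheses, the standard circle actions have Euler class zero only for special slopes \cite{Bo-Hu,Hu}.

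The same construction shows that the divisibility found by Ghys has no counterpart in dimension four. Note that every pseudo-Anosov map has a power satisfying the next hypothesis.

\begin{theorem}\label{th:B}
Let $N$ be the mapping torus of a pseudo-Anosov homeomorphism of a closed oriented surface $F$ of genus $g>1$ which fixes every singular point and every prong. For every integer $k$ with $|k|\le 2g-2$, some circle bundle over $N$ with Euler number $k$ on $F$ carries a smooth Anosov flow.
\end{theorem}

The proof of the Main Theorem starts from an idea of Calegari and Dunfield \cite{Ca-Du}, developed under the name \emph{recalibration} by Boyer, Gordon and Hu \cite{BGH}. A singular stable leaf cuts the ideal circle into $P$ intervals, and one can reassemble them in any cyclic order which is invariant under the stabilizer of the leaf. Putting the $i$-th interval at the angle $iw/P$ changes the Euler class by $(w-1)[\gamma]$. But if the stabilizer permutes the intervals transitively, as it does in (2) and (3) above, then only the values of $w$ prime to $P$ come from invariant cyclic orders. The value that kills the Euler class need not be one of them.

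Our new step is to allow several intervals to receive the same angle. We cut each of them into infinitely many arcs and shuffle the arcs together. This is reminiscent of the way Zung \cite{Zu} glues branches of a leaf space. The shuffles at different singular points interfere with one another, and the heart of the paper is to show that they commute (Proposition \ref{pro:step}) and that the order of any three points is decided after finitely many of them (Proposition \ref{pro:settle}). Section \ref{sec:euler} computes the Euler class. Theorems \ref{th:A} and \ref{th:B} are proved in Sections \ref{sec:knots} and \ref{sec:anosov}.

\section{Background}

\subsection{The orbit space of a pseudo-Anosov flow}\label{sub:orbit}

A pseudo-Anosov flow is locally modelled on an Anosov flow, except along finitely many periodic orbits where the weak foliations have $P\ge3$ prongs. Let $\Phi$ be such a flow on a closed oriented $3$-manifold $N$, and let $\Gamma=\pi_1(N)$. We use the following standard facts from \cite{Fe-Mo,Fe}.

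The space $\oo$ of orbits in the universal cover $\widetilde N$ is a plane, and $\widetilde N\cong\oo\times\RR$. In particular $H^2(\Gamma;\ZZ)=H^2(N;\ZZ)$. The plane is oriented by the orientations of $N$ and of the flow, and $\Gamma$ preserves this orientation. It carries two invariant singular foliations, stable and unstable.

\begin{enumerate}
\item[(O1)] The set $S\subset\oo$ of singular points is discrete. A leaf is either a properly embedded line, and is then called \emph{regular}, or a union of $P\ge 3$ properly embedded \emph{prongs} issuing from one singular point. A stable and an unstable leaf meet in at most one point.
\item[(O2)] The stabilizer of $z\in S$ is infinite cyclic, and one generator $g_z$ expands the unstable leaf of $z$. Only countably many leaves have a nontrivial stabilizer.
\item[(O3)] The action extends to a closed disc $\oo\cup\partial\oo$, in which every ray of a leaf converges to a point of the circle $\partial\oo$. We call these points the \emph{ends} of the leaf.
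\end{enumerate}

A \emph{perfect fit} is a proper embedding of $[0,1]^2\setminus\{(1,1)\}$ in $\oo$ sending horizontal segments into stable leaves and vertical segments into unstable leaves. If there are no perfect fits and $S\neq\emptyset$, there are no non-separated leaves and no infinite product regions, and the following holds \cite{Fe}.

\begin{enumerate}
\item[(O4)] Disjoint rays of leaves have distinct ends. Let $u$ be an unstable prong at $z\in S$. As $y\in u$ tends to $z$, the ends of a regular stable leaf through $y$ tend to the ends of the two stable prongs adjacent to $u$. As $y$ tends to infinity, they both tend to the end of $u$.
\end{enumerate}

\subsection{Cyclic orders and the Euler class}\label{sub:cyclic}

See \cite{Ca} for this material. A cyclic order $C$ on a set $Y$ unrolls to a linearly ordered set $\widetilde Y_C$, with a translation $y\mapsto y+1$ whose quotient is $Y$. If $\Gamma$ acts on $Y$ preserving $C$, the order-preserving lifts of elements of $\Gamma$ form a central extension of $\Gamma$ by $\ZZ$. Its class $e(C)\in H^2(\Gamma;\ZZ)$ is the \emph{Euler class}. It does not change when $Y$ is replaced by a nonempty invariant subset. If $Y$ is countable, it embeds equivariantly in an action of $\Gamma$ on the circle.

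If the action is faithful and $e(C)=0$, then $\Gamma$ acts faithfully on $\widetilde Y_C$, and so is left-orderable.

We denote by $e(\Phi)$ the Euler class of the action on $\partial\oo$. It is also the Euler class of the normal plane bundle of the flow. Indeed, the disc bundle $\widetilde N\times_\Gamma(\oo\cup\partial\oo)$ has a tautological section, near which its fibers are identified with discs transverse to the flow.

\section{Rearranging the ideal circle}\label{sec:construction}

From now on $\Phi$ has no perfect fits and $S\ne\emptyset$. Let $X\subset\partial\oo$ be the set of ends of stable leaves, let $X_0\subset X$ be the set of ends of regular stable leaves, and let $C_0$ be the cyclic order induced by $\partial\oo$. We will construct new invariant cyclic orders on $X_0$.

\subsection{Cuts and patterns}

Choose one singular point $z$ in each $\Gamma$-orbit. Let $v_i$, $i\in\ZZ/P$, be the ends of its stable leaf in cyclic order. We call them the \emph{vertices} of $z$. Let $u_i$ be the unstable prong lying between $v_i$ and $v_{i+1}$, with $z$ removed.

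The quotient of $\bigcup u_i$ by $g_z$ is a finite union of circles. So there is a \emph{height function} $t:\bigcup u_i\to\RR$ with $t\circ g_z=t+1$, which on each prong is a homeomorphism increasing away from $z$. Choose one point in each circle of the quotient. The stable leaves through the preimages of these points are the \emph{cuts} of $z$. By (O2) we can make these finitely many choices so that different chosen points have different heights modulo $1$, and give leaves with trivial stabilizers lying in different $\Gamma$-orbits. Transport everything by $\Gamma$ to the other singular points; heights are then defined up to an additive constant.

Thus cuts are regular leaves, different singular points have different cuts, and the cuts of $z$ have pairwise distinct heights. On each prong these heights form a bi-infinite arithmetic progression. The vertices of $z$ and the ends of its cuts are the \emph{marks} of $z$. They form a set $M(z)\subset X$, and the sets $M(z)$ are pairwise disjoint.

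\begin{define}\label{def:pattern}
Suppose that $g_z(u_i)=u_{i+\rho}$. A \emph{pattern} at $z$ is a map $\theta:\ZZ/P\to\RR/\ZZ$ such that $\theta(i+\rho)-\theta(i)$ does not depend on $i$, and such that
$$\theta(i)\ne\theta(i+1)\quad\text{and}\quad\theta(i)\ne\theta(i+2)\qquad\text{for all } i.$$
Its \emph{winding number} is the integer obtained by adding the representatives in $(0,1)$ of the differences $\theta(i+1)-\theta(i)$.
\end{define}

The basic example is
\begin{equation}\label{eq:star}
\theta(i)=iw/P,\qquad 0<w<P,\quad 2w\ne P,
\end{equation}
which has winding number $w$. We fix a pattern for each orbit of singular points and transport it by $\Gamma$. At each singular point it is well defined up to adding a constant.

\subsection{The rearrangement at one singular point}

Let $C$ be any cyclic order on $X$ which agrees with $C_0$ on $M(z)$. In this subsection intervals are taken with respect to $C$. The \emph{branches} of $z$ are the intervals $B_i=[v_i,v_{i+1})$. Two different branches $B_i,B_j$ are \emph{adjacent} if $j=i\pm1$, and \emph{tied} if $\theta(i)=\theta(j)$. Adjacent branches are never tied.

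A cut $c$ crossing $u_i$ has two ends $c'<c''$ in $B_i$. Let $d$ be the next higher cut crossing $u_i$. We call $[c',d')$ the \emph{first arc} of $c$, and $(d'',c'']$ its \emph{second arc}. Their union is the \emph{piece} of $c$. We say that $C$ is \emph{adapted to $z$} if it agrees with $C_0$ on $M(z)$ and every point of $X$ is a vertex of $z$ or lies in a piece. A branch then consists of its vertex, followed by its first arcs by increasing height, followed by its second arcs by decreasing height.

\begin{define}\label{def:sigma}
Let $C$ be adapted to $z$. For each value $\alpha$ of $\theta$, order the union of the branches $B_i$ with $\theta(i)=\alpha$ linearly as follows:

-- first their vertices, in some order fixed once and for all;

-- then all their first arcs, by increasing height;

-- then all their second arcs, by decreasing height.

\noindent Inside each arc we keep the order $C$. The \emph{rearrangement} $\sigma_zC$ is the cyclic order on $X$ obtained by placing these blocks in the cyclic order of the values $\alpha\in\RR/\ZZ$.
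\end{define}

Seen from one branch, or from two adjacent ones, a rearrangement only inserts points beside marks.

\begin{lemma}\label{le:insert}
Let $U$ be a branch of $z$ or a union of two adjacent branches. Then $\sigma_zC$ is obtained from the cyclically ordered set $(U,C)$ by enlarging each mark in $U$ to an interval, adding to it points of $X\setminus U$. The way in which these points are distributed and ordered depends only on the ordered interval $X\setminus U$.

If $U$ is a single branch, the other branches which are not tied with $U$ are added to the vertex of $U$, and each piece of a branch tied with $U$ is added to the two ends of a single cut.
\end{lemma}

\begin{proof}
The order inside a branch is unchanged, and adjacent branches lie in different blocks. So the cyclic order on $U$ is unchanged.

Let $B_i\subset U$, and consider the piece of a cut of height $h$ in a branch tied with $B_i$. Let $d$ be the lowest cut crossing $u_i$ whose height exceeds $h$. Relative to $U$, the first arc of the piece comes immediately before $d'$, and its second arc immediately after $d''$. The vertices of the branches tied with $B_i$ come immediately before or after $v_i$. Finally, a block which does not meet $U$ comes immediately before one of the vertices in $U$.
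\end{proof}

\begin{define}
A subset $F\subset X$ is \emph{inert at $z$}, for the order $C$, if it is contained in the union of two adjacent branches of $z$.
\end{define}

By Lemma \ref{le:insert}, $\sigma_z$ does not change the cyclic order of a set which is inert at $z$.

\subsection{Finitely many rearrangements}

Two disjoint finite subsets of $X$ are \emph{unlinked} if each lies in one complementary interval of the other.

\begin{define}
Let $Z\subset S$ be finite. A cyclic order $C$ on $X$ is \emph{admissible outside $Z$} if:
\begin{enumerate}
\item[(A1)] $C$ is adapted to every $z\in S\setminus Z$;
\item[(A2)] the vertex sets of the points of $S\setminus Z$, and the pairs of ends of their cuts, are pairwise unlinked;
\item[(A3)] $M(z')$ is inert at $z$ for all distinct $z,z'\in S\setminus Z$.
\end{enumerate}
\end{define}

\begin{lemma}\label{le:start}
The order $C_0$ is admissible outside $\emptyset$. Moreover, if $z\ne z'$, the set $\widehat M(z')$ formed by the vertices of $z'$ and the ends of all regular stable leaves meeting the unstable leaf of $z'$ is inert at $z$.
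\end{lemma}

\begin{proof}
Property (A1) follows from (O4), and (A2) holds because distinct stable leaves are disjoint. By (O1), the unstable leaf of $z'$ meets the stable leaf of $z$ at most once, and not at $z$. So it meets at most two of the sectors into which the latter divides $\oo$, and these are adjacent. The stable leaves defining $\widehat M(z')$ lie in the same sectors. Since $M(z')\subset\widehat M(z')$, this also gives (A3).
\end{proof}

Let $C$ be admissible outside $Z$, and let $a,z\in S\setminus Z$ be distinct. By (A3), $\sigma_a$ preserves the order on $M(z)$, so the branches of $z$ are defined for $\sigma_aC$ as well. Call the number $i$ of the branch of $z$ containing a point its \emph{$z$-index}. By (A2), all vertices of $z$ lie in one branch $A$ of $a$. Lemma \ref{le:insert}, applied to $U=A$, gives two rules.

\begin{enumerate}
\item[(R1)] If $x$ lies in $A$, or in a branch of $a$ not tied with $A$, then $\sigma_a$ does not change the $z$-index of $x$.
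\item[(R2)] If $x\notin A$, its old $z$-index is that of the vertex of $A$. Its new $z$-index is the old $z$-index of a mark of $a$, which depends only on $x$ and $A$.
\end{enumerate}

By (R2) and (A3), \emph{any set disjoint from $A$ is inert at $z$ for $\sigma_aC$.}

\begin{proposition}\label{pro:step}
Let $C$ be admissible outside $Z$, and let $a,z\in S\setminus Z$ be distinct.
\begin{enumerate}
\item If $F$ is inert at $a$ and at $z$ for $C$, then it is inert at $z$ for $\sigma_aC$.
\item The order $\sigma_aC$ is admissible outside $Z\cup\{a\}$.
\item We have $\sigma_z\sigma_aC=\sigma_a\sigma_zC$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $A$ be as above. If $F$ meets no branch tied with $A$, apply (R1). Otherwise $F$ is disjoint from $A$, because it is inert at $a$ and tied branches are not adjacent. So it is inert at $z$ for $\sigma_aC$.

(2) Property (A3) follows from (1). For (A1), choose two adjacent branches of $a$ containing $M(z)$. By Lemma \ref{le:insert}, the new position of any point relative to $M(z)$ is its own old position or that of a mark of $a$. So every point other than a vertex of $z$ still lies in a piece of $z$.

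For (A2), let $L,L'$ be two of the finite sets in question, belonging to singular points outside $Z\cup\{a\}$. By (A1) and (A2) for $C$, each of them lies in a single piece of $a$. If these pieces are in the same branch, the order on $L\cup L'$ is unchanged. If they are in different blocks, then $L$ and $L'$ end up in disjoint intervals. If they are in tied branches, then relative to the branch containing $L$, the set $L'$ is placed beside the two ends of one cut of $a$, and this cut is unlinked with $L$. In every case $L$ and $L'$ remain unlinked.

(3) Let $U$ be a union of two adjacent branches of $a$ containing $M(z)$, and let $U'$ be a union of two adjacent branches of $z$ containing $M(a)$. Let $V$ and $V'$ be their complements. The interval $V'$ contains no mark of $a$, and it contains a vertex of $z$. Hence $V'\subset U$, and $X$ is the disjoint union of $V$, $V'$ and $W=U\cap U'$.

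By Lemma \ref{le:insert}, $\sigma_a$ removes $V$ and adds its points to the marks of $a$ in $W$. These marks lie in $U'$ and are not marks of $z$. So afterwards the complement of the two chosen branches of $z$ is still $V'$, with the same order. Then $\sigma_z$ removes $V'$ and adds its points to the marks of $z$ in $W$, exactly as it would have done for $C$. The result is $(W,C)$ with the marks of $a$ and of $z$ enlarged to intervals. This description is symmetric in $a$ and $z$.
\end{proof}

Hence, for each finite $Z\subset S$, applying the rearrangements $\sigma_z$, $z\in Z$, to $C_0$ in any order gives one and the same cyclic order $C_Z$. It is admissible outside $Z$.

The only choice in Definition \ref{def:sigma} which is not equivariant is the order of the vertices inside a block. The vertices of $z$ play no role once $\sigma_z$ has been performed, so this choice does not affect the order on $X_0$. Therefore
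\begin{equation}\label{eq:equiv}
g(C_Z)=C_{gZ}\quad\text{on }X_0,\qquad\text{for all }g\in\Gamma .
\end{equation}

\subsection{Passing to the limit}

Say that a finite set $Z\subset S$ \emph{settles} $F\subset X$ if $F$ is inert at every point of $S\setminus Z$ for the order $C_Z$. In that case, by Proposition \ref{pro:step}(1), every finite $Z'\supset Z$ also settles $F$, and $C_{Z'}$ agrees with $C_Z$ on $F$.

\begin{lemma}\label{le:finite}
For the order $C_0$, a pair $\{x,y\}\subset X_0$ is inert at all but finitely many singular points.
\end{lemma}

\begin{proof}
Join the stable leaves of $x$ and $y$ by a path made of finitely many segments of regular stable and regular unstable leaves. If the pair is not inert at $z$, the path crosses two different stable prongs of $z$. By (O1) it does so along two disjoint unstable segments $I$ and $J$. So an arc of the stable leaf of $z$ joins $I$ to $J$ through $z$.

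We claim that at most two singular points can do this for given $I$ and $J$. Among three disjoint arcs from $I$ to $J$, one has bounded complementary regions on both sides. A third stable prong of its singular point enters one of these regions. It cannot leave, since it can neither cross another stable leaf nor meet $I$ or $J$. This contradicts its properness.
\end{proof}

\begin{proposition}\label{pro:settle}
Every subset of $X_0$ with at most three points is settled by some finite set.
\end{proposition}

\begin{proof}
We first note that for an order admissible outside $Z$,
\begin{itemize}
\item[$(*)$] three given points lie in three different branches of at most one $z\in S\setminus Z$.
\end{itemize}
Indeed, if $z'\ne z$, then by (A2) all branches of $z$ but one lie in a single branch of $z'$.

Consider a pair $\{x,y\}$ and an order $C_Z$. Call $z\in S\setminus Z$ \emph{active} if the pair is not inert at $z$. Call an active point \emph{tied} or \emph{untied} according as its branches containing $x$ and $y$ are tied or not. For $Z=\emptyset$ there are finitely many active points, by Lemma \ref{le:finite}. We show that their number, if positive, can be decreased by enlarging $Z$.

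Let $a$ be active, and apply $\sigma_a$. Let $z\notin Z\cup\{a\}$, and let $A$ be the branch of $a$ containing the vertices of $z$. If $A$ contains neither $x$ nor $y$, then $z$ is not active afterwards. So suppose, say, that $x\in A$.

\smallskip
\noindent{\bf Case 1: $a$ is untied.} By (R1), the $z$-indices of $x$ and $y$ do not change. So no new active point appears, and no untied active point becomes tied. The number of active points decreases.

\smallskip
\noindent{\bf Case 2: $a$ is tied.} The $z$-index of $x$ does not change. That of $y$ changes from the index of the vertex $v$ of $A$ to the index of a mark $m$ of $a$, where $m$ is the same for all $z$ with vertices in $A$. By (A3), the indices of $v$ and $m$ differ by at most $1$.

Suppose that $z$ was not active and becomes active. Then, for $C_Z$, the points $x,v,m$ lie in three consecutive branches of $z$, with $v$ in the middle one. By $(*)$ there is at most one such $z$. The new indices of $x$ and $y$ differ by $2$, so $z$ is untied, by Definition \ref{def:pattern}.

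The same holds for the branch of $a$ containing $y$. So $\sigma_a$ removes $a$ from the active points and creates at most two new ones, both untied. By Case 1 we can get rid of these without creating any others. Again the number of active points has decreased.

\smallskip
Thus every pair is settled by a finite set. Given three points, choose $Z$ settling all three pairs. If the triple is not inert at $z\notin Z$, its points lie in three pairwise adjacent branches, so $z$ has three prongs. By $(*)$ there is at most one such $z$. It has no tied branches, so by (R1) the rearrangement $\sigma_z$ changes no index at any other point. Hence $Z\cup\{z\}$ settles the triple.
\end{proof}

\begin{corollary}\label{cor:limit}
There is a $\Gamma$-invariant cyclic order $C_\infty$ on $X_0$ which agrees on each finite subset with $C_Z$, for all sufficiently large finite $Z\subset S$.
\end{corollary}

\begin{proof}
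By Proposition \ref{pro:settle}, the orientation of each triple is eventually constant. The axioms of a cyclic order involve at most four points at a time, so they pass to the limit. Invariance follows from \eqref{eq:equiv}.
\end{proof}

\section{Computing the Euler class}\label{sec:euler}

\begin{proposition}\label{pro:euler}
Let $w_i$ be the winding number of the pattern chosen for the singular orbit $\gamma_i$. Then
$$e(C_\infty)=e(\Phi)+\sum_i(w_i-1)[\gamma_i]\quad\text{in }H^2(N;\ZZ).$$
\end{proposition}

\begin{proof}
Let $\widetilde X_0$ and $\widetilde X_\infty$ be the unrollings of $(X_0,C_0)$ and $(X_0,C_\infty)$. Suppose that the two cyclic orders agree on a nonempty set $F\subset X_0$. Let $\TT(F)$ be the set of order isomorphisms, covering the identity of $F$, from the preimage of $F$ in $\widetilde X_0$ to its preimage in $\widetilde X_\infty$. The group $\ZZ$ acts simply transitively on $\TT(F)$, and restriction to a nonempty subset of $F$ is a bijection.

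Let $R\subset\oo\setminus S$ be a small open rectangle with stable and unstable sides, and let $F_R$ be the set of ends of regular stable leaves meeting $R$. By (O1), $R$ meets at most one stable prong of each singular point. So $F_R$ is inert at every singular point for $C_0$, and the two orders agree on it. The sets $\TT(F_R)$ therefore fit together to form a principal $\ZZ$-bundle over $\oo\setminus S$. Let $\TT$ be its pullback to the complement $\widetilde N^*$ of the singular orbits in $\widetilde N$. Let $E$ be the group of automorphisms of $\TT$ which cover elements of $\Gamma$.

If $g_0$ and $g_\infty$ are lifts of the same $g\in\Gamma$ to $\widetilde X_0$ and $\widetilde X_\infty$, then $\tau\mapsto g_\infty\tau g_0^{-1}$ is an element of $E$ covering $g$. It does not change when both lifts are composed with the unit translation. So $E$ is a central extension of $\Gamma$ by $\ZZ$, and it is the Baer difference of the two extensions by lifts. Its class is $e(C_\infty)-e(\Phi)$.

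Next we find the monodromy of $\TT$ around a singular point $z$, with $P$ prongs and winding number $w$. By Lemma \ref{le:start} and Proposition \ref{pro:step}(1), rearrangements at points other than $z$ do not change the order on $\widehat M(z)$. Performing $\sigma_z$ last, we see that $C_\infty$ agrees with $\sigma_zC_0$ on $\widehat M(z)\cap X_0$. This set contains $F_R$ for all small rectangles $R$ near $z$.

Choose a point $x_i$ of this set in each branch $B_i$, and put $x_P=x_0$. In either unrolling, choose successive lifts with $\tilde x_i<\tilde x_{i+1}<\tilde x_i+1$. Continuing an element of $\TT$ across the stable prong between $B_i$ and $B_{i+1}$ preserves these inequalities. We end with $\tilde x_P=\tilde x_0+1$ in $\widetilde X_0$, and with $\tilde x_P=\tilde x_0+w$ in $\widetilde X_\infty$. So the monodromy is $w-1$.

Now take a complex line bundle on $N$ with a section $\varsigma$ that vanishes only along the orbits $\gamma_i$, with multiplicity $w_i-1$. Its Euler class is $\sum(w_i-1)[\gamma_i]$. The universal cover of its unit circle bundle is an $\RR$-bundle over $\widetilde N$, and the deck group is the corresponding central extension of $\Gamma$. The preimage of $\varsigma/|\varsigma|$ is a principal $\ZZ$-bundle over $\widetilde N^*$, invariant under this group, with monodromy $w_i-1$ around each lift of $\gamma_i$. Since meridians generate $H_1(\widetilde N^*)$, such a bundle is determined by these monodromies. Hence
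$$e(C_\infty)-e(\Phi)=\epsilon\sum_i(w_i-1)[\gamma_i],$$
where the sign $\epsilon$ depends only on orientation conventions, and not on the flow.

To determine it, take the suspension of a pseudo-Anosov map of a closed surface $F$, with $w_i=P_i-1$. Then $e(\Phi)$ takes the value $\chi(F)<0$ on $F$, and each $[\gamma_i]$ is positive on $F$. If $\epsilon=-1$, the Euler number of $C_\infty$ on $F$ would be less than $\chi(F)$. This contradicts the Milnor--Wood inequality \cite{Wo}. So $\epsilon=1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
If there is no singular orbit, use the action on $\partial\oo$. Otherwise use the patterns \eqref{eq:star} with $w_i=m_i+1$. Restrict $C_\infty$ to the orbit of an end of a cut, on which $\Gamma$ acts freely. As recalled in Section \ref{sub:cyclic}, this gives a faithful action on the circle. Its Euler class is given by Proposition \ref{pro:euler}.
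\end{proof}

\begin{corollary}
Let $\Phi$ be a pseudo-Anosov flow without perfect fits on a rational homology sphere $N$. If some singular orbit generates $H_1(N;\ZZ)$ and has more than $2|H_1(N;\ZZ)|$ prongs, then $\pi_1(N)$ is left-orderable.
\end{corollary}

\begin{proof}
For this orbit $\gamma$, at least two integers $m\in[0,P-2]$ satisfy $e(\Phi)+m[\gamma]=0$. At most one of them is excluded.
\end{proof}

\section{Left-orderable surgeries on fibered knots}\label{sec:knots}

Let $K$ be a hyperbolic fibered knot of genus $g$ in an integral homology sphere. Its exterior is the mapping torus of a pseudo-Anosov map of the fiber $F$, and carries the suspension flow, tangent to the boundary torus. Let $\mu,\lambda$ be the standard meridian and longitude, with $\mu$ crossing $F$ in the direction of the flow. The stable prongs at $\partial F$ sweep out a union of closed orbits on the boundary torus. Its class is the \emph{degeneracy locus}
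$$\delta=n\mu+k\lambda .$$
Here $n\ge1$ is the number of prongs at $\partial F$, and $k/n$ is the fractional Dehn twist coefficient. Let $N_r$ be the result of surgery with slope $r=p/q$, where $q>0$ and $\gcd(p,q)=1$.

\begin{theorem}\label{th:knots}
Suppose that $n-kr\neq0$ and that, for some integer $j$,
\begin{equation}\label{eq:criterion}
\frac{2g-1-jr}{n-kr}\ \in\ (0,1)\setminus\{\tfrac12\}.
\end{equation}
Then $\pi_1(N_r)$ is left-orderable.
\end{theorem}

\begin{proof}
Let $\eta$ be the sign of $nq-kp$, and put
$$P=|nq-kp|,\qquad w=\eta\,\bigl((2g-1)q-jp\bigr).$$
The hypothesis says that $0<w<P$ and $2w\ne P$. In particular $P\ge3$. Collapsing the boundary torus along curves of slope $r$, as in Fried \cite{Fr}, gives a pseudo-Anosov flow $\Phi$ on $N_r$. The core $\gamma$ of the filling is a singular orbit with $P$ prongs.

It is well known that $\Phi$ has no perfect fits (compare \cite{Ag-Ts}), and we recall why. After shrinking it towards its missing corner, a perfect fit would contain no singular point. It would then lift to the universal cover of the fiber punctured at its singularities. The transverse measures identify the lift with a bounded Euclidean rectangle minus a corner. Near that corner it projects to a quadrant at some point of the completed flat surface. So it accumulates at a point of $\oo$, and is not proper.

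We compute $e(\Phi)$, identifying $H^2(N_r;\ZZ)$ with $H_1(N_r;\ZZ)$ (compare \cite{Bo-Hu,Hu}). On the knot exterior, the normal bundle of the flow is the tangent bundle of the fibration. Extend the outward normal of the boundary to a generic section of it. The zero set has intersection number $\chi(F)=1-2g$ with $F$, and so is homologous to $(1-2g)\mu$. The section extends radially over the filling, with a zero of index $1$ along $\gamma$. Thus $e(\Phi)=(1-2g)\mu+[\gamma]$.

In the filling solid torus, the class $x\mu+y\lambda$ is $\pm(xq-yp)$ times the core. Since $\delta$ is a positive multiple of $\gamma$, the sign is $\eta$. So $\mu=\eta q[\gamma]$, and
$$e(\Phi)+(w-1)[\gamma]=\bigl(w-\eta(2g-1)q\bigr)[\gamma]=-\eta jp\,[\gamma].$$
This is zero, because $H_1(N_r;\ZZ)\cong\ZZ/p$. Apply the Main Theorem with $m=w-1$ for $\gamma$, and $m=0$ for the other singular orbits. We obtain a faithful action on the circle with Euler class zero.
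\end{proof}

\begin{corollary}\label{cor:ranges}
The group $\pi_1(N_r)$ is left-orderable:
\begin{enumerate}
\item[(a)] for every $r$ with $2|r|<|n-kr|$, and hence for all $r$ near $0$;
\item[(b)] for all but finitely many $r<n/2$, if $k=1$;
\item[(c)] for every $r<2g-1$ with $r\ne4g-2-n$, if $k=1$ and $n\ge2g$;
\item[(d)] for every $r$, if $k=0$ and $2g\le n<4g-2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $\pi_1(N_0)$ is an extension of $\ZZ$ by an orientable surface group, so it is left-orderable. Let $r\ne0$. The numbers $2g-1-jr$ form an arithmetic progression with step $|r|$. We need a term strictly between $0$ and $n-kr$ which is not the midpoint.

In (a) there are at least two terms in this interval. In (b) we have $|r|<n-r$, so there is at least one. It is the midpoint only if $(2j-1)r=4g-2-n$, and by (a) we may assume that $|r|\ge n/3$. Only finitely many $r$ satisfy both conditions. For (c) take $j=1$, and for (d) take $j=0$.
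\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
For a hyperbolic fibered knot in $S^3$, either $k=0$, or $|k|=1$ and $n\ge2$ \cite{Ga,Ka-Ro}. In both cases $|r|<1/2$ implies $2|r|<|n-kr|$. So (1) follows from Corollary \ref{cor:ranges}(a), and (2) follows from (b).

For (3), we may assume after mirroring that the lens space surgery has positive slope $p_0$. This slope is an integer \cite{CGLS}. The manifold $S^3_r(K)$ is an L-space exactly when $r\ge2g-1$ \cite{Oz-Sz}. The open book of $K$ supports the tight contact structure \cite{He}, so its fractional Dehn twist coefficient is positive \cite{HKM}, and $k=1$.

If $|n-p_0|\ge2$, Fried's construction would give a pseudo-Anosov flow on a lens space, which is impossible. So $n\ge p_0-1$. Greene \cite{Gr} proved that
$$2g-1\le p_0-2\sqrt{(4p_0+1)/5}$$
for nontrivial knots other than the trefoil, and this gives $p_0\ge2g+1$. Hence $n\ge2g$, and Corollary \ref{cor:ranges}(c) applies.
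\end{proof}

\begin{remark}
If $k=1$ and $n<2g-1$, then \eqref{eq:criterion} holds with $j=1$ for every $r>2g-1$ other than $4g-2-n$. So the L-space conjecture predicts that $n\ge2g-1$ for every hyperbolic knot with a positive L-space surgery. We do not prove this inequality.
\end{remark}

\section{Anosov flows on circle bundles over fibered manifolds}\label{sec:anosov}

We use the following criterion.

\begin{theorem}[{\cite[Theorem 1.2]{FMP}}]\label{th:FMP}
Let $N$ be a closed hyperbolic manifold. Suppose that $\pi_1(N)$ acts minimally on $S^1$, and that there is a continuous equivariant map $S^1\to\partial\widetilde N$ for which the set of points with more than one preimage has Lebesgue measure zero. Then $(\widetilde N\times S^1)/\pi_1(N)$ carries a smooth Anosov flow.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:B}]
The manifold $N$ is hyperbolic, by Thurston's theorem. Let $\Phi$ be the suspension flow. It has no perfect fits, and $\oo$ is the universal cover of $F$.

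Since $\rho=0$ at every singular point, the formula $\theta(i)=iw/P+i\varepsilon$, for $0\le i<P$ and $\varepsilon>0$ small, defines a pattern. It has no tied branches and has winding number $w$, for \emph{every} $w$ with $0<w<P$. Each singular orbit meets $F$ once, and $\sum(P_i-2)=4g-4$. So by Proposition \ref{pro:euler} we can choose such patterns so that $e(C_\infty)$ takes any prescribed integer value between $2-2g$ and $2g-2$ on $F$.

Without ties, a rearrangement moves each branch as a whole. It follows by induction that the ends of a regular stable leaf divide $X_0$ into the same two subsets for every $C_Z$, and hence for $C_\infty$, as for $C_0$.

Fix a countable invariant family of regular stable leaves whose union is dense in $\oo$, and let $Y$ be the set of their ends. Embed $(Y,C_\infty)$ equivariantly in an action of $\Gamma$ on a circle $S^1$. Let $f:\partial\oo\to\partial\widetilde N$ be the Cannon--Thurston map \cite{Ca-Th}. It is continuous and equivariant, and is constant on the ends of each stable leaf. Almost every point has a single preimage \cite{FMP}.

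\medskip
\noindent{\bf Claim 1:} {\em $f|_Y$ extends to a continuous equivariant map $f':S^1\to\partial\widetilde N$.}
\medskip

In the disc $\oo\cup\partial\oo$, the closure of each stable leaf, and each point of $\partial\oo\setminus X$, has a basis of neighborhoods bounded by finitely many leaves of our family. Given $\varepsilon>0$, compactness provides finitely many of these leaves which cut the disc into closed regions whose ideal points have $f$-image of diameter at most $\varepsilon$. The ends of these leaves cut $S^1$ into closed arcs. No chosen leaf separates two points of $Y$ in the same arc, so all of them belong to one region. Thus $f|_Y$ varies by at most $\varepsilon$ on each arc. It therefore has a unique continuous extension which is constant on each interval disjoint from $Y$. Uniqueness gives equivariance.

\medskip
\noindent{\bf Claim 2:} {\em $f'$ is constant on each interval $J$ complementary to a minimal set.}
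\medskip

Suppose not. The stabilizer of $J$ fixes the image of an endpoint, so it is trivial or cyclic. Let $\xi\in f'(J)$. Since $\xi$ is a conical limit point, there are distinct $g_m\in\Gamma$, with $g_m^{-1}$ converging to $\xi$, such that $f'(g_mJ)$ has diameter bounded below. By uniform continuity, only finitely many complementary intervals have this property. So a subsequence of the $g_m$ lies in one coset of the stabilizer, and $\xi$ belongs to the limit set of the stabilizer. Hence the connected set $f'(J)$ has at most two points, a contradiction.

\medskip
There is no finite orbit in $S^1$, because there is none in $\partial\widetilde N$. Collapsing the intervals of Claim 2, we may thus assume that the action is minimal. This does not change the Euler class. Now $f'$ is not constant on any interval, since the set where it is locally constant is open, invariant and not the whole circle.

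Finally, let $\xi$ have a single preimage $x$ under $f$. Then $x\notin X$, so $x$ is the intersection of nested arcs of $\partial\oo$ cut off by leaves of our family. Let $I_1\supset I_2\supset\cdots$ be the corresponding arcs of $S^1$. The map $f'$ omits $\xi$ outside each $I_m$, and it equals $\xi$ on $\bigcap I_m$. So this intersection is a point, and $\xi$ has a single preimage under $f'$. Theorem \ref{th:FMP} applies.
\end{proof}

\begin{remark}
The condition $2m_i\ne P_i-2$ in the Main Theorem is used only in Case 2 of Proposition \ref{pro:settle}, and it is the source of the exceptional slopes in Theorem \ref{th:A}. The proof above shows that it can be dropped for an orbit whose return map fixes the prongs. We do not know whether it can be dropped in general. When the invariant foliations are orientable, the excluded pattern groups the branches according to the transverse orientation, which is the situation studied by other methods in \cite{Zu,Zh}.
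\end{remark}

\end{document}
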